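\documentclass[a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\lcm}{lcm}

\title{The least non-Wieferich base is bounded on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For an odd prime $p$, let $\ell_p$ be the least positive integer $a$ such
that $a^{p-1} \not\equiv 1 \pmod{p^2}$.  Lenstra conjectured that $\ell_p
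\leq 3$, but even for almost all primes, the best known bound has been
$(\log p)^{3/2 + \varepsilon}$.  We prove that $\ell_p$ is bounded on
average, as is every power of it.  In particular, for almost all $p$ it is
smaller than any prescribed function tending to infinity.  We also show that
for almost all bases, the Wieferich primes have small lower density.  Both
results follow from a bound on the fibres of the truncated logarithm, which
is proved by running Stepanov's method in characteristic zero, with a single
auxiliary polynomial serving many primes.
\end{abstract}

\tableofcontents

\section{Introduction}

Fermat's little theorem says that $a^{p-1} \equiv 1 \pmod{p}$ whenever $p$
does not divide $a$.  Occasionally the congruence also holds modulo $p^2$,
and $p$ is then called a \textbf{Wieferich prime to base $a$}.  This is
expected to be very rare, and it should be rarer still for a prime to be
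Wieferich to several small bases at once.  To measure what can be proved, put
\begin{equation}
\ell_p = \min \{ a \geq 1 : a^{p-1} \not\equiv 1 \pmod{p^2} \}.
\end{equation}

Lenstra~\cite{Len} showed that $\ell_p \leq 4(\log p)^2$ for every odd prime
$p$, and conjectured that $\ell_p \leq 3$.  Granville~\cite{Gra} made the
weaker conjecture that $\ell_p = o((\log p)^{1/4})$.  (See the introduction
to~\cite{BFKS} for both conjectures.)  Neither has been known even for almost
all primes, where the record is Shteinikov's bound $\ell_p \leq (\log p)^{3/2
+ \varepsilon}$~\cite{Sht}.

We remove the power of $\log p$ altogether.  The main result
(Theorem~\ref{thm:tail}) is that
\begin{equation}
\label{eq:intro-tail}
\#\{ p \leq x : \ell_p > y \}
\ll
\pi(x) \exp\biggl( -\frac{\sqrt{y}}{40 \log y} \biggr)
\end{equation}
uniformly in $x, y \geq 2$.  It follows that
\begin{equation}
\sum_{p \leq x} \ell_p \ll \pi(x),
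\end{equation}
which determines the average size of $\ell_p$ up to a constant factor.  It
also follows that if $\psi$ is any function tending to infinity, then $\ell_p
\leq \psi(p)$ for almost all $p$.  In particular, Granville's conjecture holds
on a set of primes of density one.  For \emph{all} primes, the conjectures of
Lenstra and Granville remain open.

The proof begins by turning the Wieferich condition, which is a congruence
modulo $p^2$, into an equation in the field $\Fp$.  This is done by the
truncated logarithm
\begin{equation}
L_p(X) = \sum_{r = 1}^{p - 1} \frac{X^r}{r} \in \Fp[X].
\end{equation}
If $p$ is Wieferich to the bases $a$ and $b$, then the value of $L_p$ at
$a/(a - b)$ depends only on the difference $a - b$
(Section~\ref{sec:fermat}).  So a prime with $\ell_p > y$ makes $L_p$ constant
on a certain set of rational numbers, and this set depends on $y$ but not on
$p$.

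For a single prime, that is not enough for a contradiction: Stepanov's method
limits the fibres of $L_p$ to $O(p^{2/3})$ elements, whereas our set may have
bounded size.  But it is too much to ask of many primes together.  The reason
is that, apart from its constant term, the Taylor expansion of $L_p$ at a
rational point agrees to order $p$ with a power series over $\Q$ that does
not depend on $p$ (Section~\ref{sec:lift}).  We can therefore construct
Stepanov's auxiliary polynomial once, over $\Z$, and use it for all the
offending primes in an interval $(x/2, x]$.  Modulo each of them, it produces
a polynomial with more zeros than its degree.  This makes certain integers
divisible by so many primes that they must vanish, which contradicts a zero
estimate in characteristic zero (Section~\ref{sec:zero}).

The outcome (Section~\ref{sec:fibres}) is that on any set of $J$ rational
numbers of height at most $H$, the largest fibre of $L_p$ has
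\begin{equation}
O\bigl( J^{6/7} (\log H)^{3/7} \bigr)
\end{equation}
elements on average over $p$.  There is no dependence on the size of the
primes.  We deduce~\eqref{eq:intro-tail} in Section~\ref{sec:least}.  In
Section~\ref{sec:bases}, we use the same bound to show that for all but
$O(B^{0.97})$ of the bases $a \leq B$, the Wieferich primes to base $a$ have
lower density at most $B^{-1/25}$.

\paragraph{Related work}
Bourgain, Ford, Konyagin and Shparlinski~\cite{BFKS} lowered the exponent $2$
in Lenstra's bound to $463/252 + o(1)$ for all primes, and
Shkredov~\cite{Shk} lowered it slightly further.  It is also proved
in~\cite{BFKS} that $\ell_p \leq (\log p)^{5/3 + \varepsilon}$ for all but
$O(x^{1 - \delta})$ primes $p \leq x$, where $\delta = \delta(\varepsilon) >
0$.  For $y$ as large as that, their exceptional set is smaller than ours.
The new information in~\eqref{eq:intro-tail} concerns smaller $y$, all the way
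down to constants.

There has been recent progress on individual bases.  Bachmann, adapting a
determinant method of Matsusaka, proved that infinitely many primes are not
Wieferich to base $2$, and Ogarko~\cite{Oga} proved that these primes have
lower density greater than $1/3$; see~\cite{Oga} for the history.  So the
primes with $\ell_p > y$ were known to have upper density less than $2/3$,
but not, to our knowledge, to have density tending to zero with $y$.  The
preprint~\cite{LPF} bounds the frequency with which a high power of $p$
divides $a^{p-1} - 1$, for a fixed base $a$.  As noted there, its estimate
says nothing about divisibility by $p^2$.

Our argument combines several older ideas.  The formula for $L_p$ in terms of
Fermat quotients is classical.  It exhibits $L_p$ as the analogue mod $p$ of
binary entropy, as explained by Kontsevich~\cite{Kon} and
Leinster~\cite{Lei}.  The bound $O(p^{2/3})$ is due to Mit'kin~\cite{Mit} and
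Heath-Brown~\cite{HB}, and we take from~\cite{HB} the use of a polynomial in
$X$, $X^p$ and $L_p(X)$.  Constructing an auxiliary function over $\Z$ and
eliminating a variable by differentiation are standard in the method of Siegel
and Shidlovskii~\cite{Shi}.  Playing divisibility by many primes against the
size of such a function goes back at least to the Chudnovskys~\cite{CC}.
Finally, the choice of a popular difference in Section~\ref{sec:least} follows
Erd\H{o}s, Stewart and Tijdeman~\cite{EST}.

\paragraph{Conventions}
The letter $p$ is reserved for odd primes.  Implied constants are absolute
unless a subscript indicates otherwise.  A rational number has \textbf{height
at most $H$} if it can be written as $a/b$ with $|a| \leq H$ and $1 \leq b
\leq H$.  It is a \textbf{$p$-unit} if, in lowest terms, neither its numerator
nor its denominator is divisible by $p$, and we then also regard it as an
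element of $\Fp$.

Besides Lenstra's bound, we use Siegel's lemma (quoted in
Section~\ref{sec:fibres}) and the Chebyshev-type estimates $\log \lcm(1,
\ldots, n) \ll n$, $\pi(x) \leq 2x/\log x$ for $x > 1$, and $\pi(x) \geq
x/\log x$ for $x \geq 17$.

\section{Fermat quotients and the truncated logarithm}
\label{sec:fermat}

The \textbf{Fermat quotient} of a $p$-unit $t$ is
\begin{equation}
q_p(t) = \frac{t^{p - 1} - 1}{p} \bmod p.
\end{equation}
It satisfies $q_p(st) = q_p(s) + q_p(t)$ and $q_p(-1) = 0$, and it vanishes at
an integer $a$ exactly when $p$ is Wieferich to base $a$.  So if $\ell_p > y$,
then $q_p$ vanishes on every product of primes not exceeding $y$.

Although $q_p(t)$ depends on $t$ modulo $p^2$, the following combination
depends only on $t$ modulo $p$ (compare Section~3 of~\cite{Lei}).

\begin{lemma}
\label{lemma:entropy}
If $t$ and $1 - t$ are $p$-units, then
\begin{equation}
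L_p(t) = -t\, q_p(t) - (1 - t)\, q_p(1 - t).
\end{equation}
\end{lemma}

\begin{proof}
We evaluate $(1 - t^p - (1 - t)^p)/p$ modulo $p$ in two ways.  Expanding by
the binomial theorem and using $\frac{1}{p}\binom{p}{r} \equiv (-1)^{r - 1}/r
\pmod{p}$ for $0 < r < p$ gives the left-hand side.  Writing the numerator as
$(t - t^p) + ((1 - t) - (1 - t)^p)$ gives the right-hand side.
\end{proof}

\begin{cor}
\label{cor:difference}
Let $a$, $b$ and $k = a - b$ be integers not divisible by $p$.  If $q_p(a) =
q_p(b)$, then
\begin{equation}
L_p(a/k) = q_p(k) - q_p(a).
\end{equation}
\end{cor}

\begin{proof}
Put $t = a/k$, so that $1 - t = -b/k$.  Then $q_p(t)$ and $q_p(1 - t)$ are
both equal to $q_p(a) - q_p(k)$, and Lemma~\ref{lemma:entropy} applies.
\end{proof}

\begin{example}
Suppose that $p > 3$ is Wieferich to both the bases $2$ and $3$.  Since
\begin{equation}
2 - 1 = 3 - 2 = 4 - 3 = 9 - 8 = 1,
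\end{equation}
the polynomial $L_p$ vanishes at $2$, $3$, $4$ and $9$.  These four points are
the same for every such prime.
\end{example}

\section{Lifting to characteristic zero}
\label{sec:lift}

For $t \in \Q \setminus \{0, 1\}$, define a formal power series $\lambda_t \in
\Q[[U]]$ by
\begin{align}
\lambda_t(U)
&=
-t \log\Bigl(1 + \frac{U}{t}\Bigr)
- (1 - t) \log\Bigl(1 - \frac{U}{1 - t}\Bigr)
\\
\label{eq:lambda-series}
&=
\sum_{n \geq 1}
\biggl( \frac{(-1)^n}{t^{n - 1}} + \frac{1}{(1 - t)^{n - 1}} \biggr)
\frac{U^n}{n}.
\end{align}
It has constant term zero, and writing $X = t + U$,
\begin{equation}
\label{eq:lambda-ode}
\lambda_t'(U) = \frac{X - t}{X(1 - X)}.
\end{equation}

\begin{defn}
For $\Phi \in \Q[X, Y, Z]$ and $t \in \Q \setminus \{0, 1\}$, the
\textbf{germ} of $\Phi$ at $t$ is the power series
\begin{equation}
\Phi_t(U)
=
\Phi\bigl(t + U,\, t,\, \lambda_t(U)\bigr)
=
\sum_{m \geq 0} \Phi_{t, m} U^m.
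\end{equation}
We say that $\Phi$ has \textbf{order at least $M$} at $t$ if $\Phi_{t, m} = 0$
for all $m < M$.
\end{defn}

No prime appears in this definition.  Nevertheless, germs compute Taylor
coefficients in characteristic $p$:

\begin{lemma}
\label{lemma:reduce}
Let $t$ and $1 - t$ be $p$-units, let $\Phi \in \Z[X, Y, Z]$, and put
\begin{equation}
\phi(X) = \Phi\bigl(X,\, X^p,\, L_p(X) - L_p(t)\bigr) \in \Fp[X].
\end{equation}
Then for $0 \leq m < p$, the rational number $\Phi_{t, m}$ has denominator
prime to $p$, and its reduction mod $p$ is the coefficient of $U^m$ in $\phi(t
+ U)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:lambda-series}, the coefficients of $\lambda_t$ in degrees less
than $p$ have denominators prime to $p$.  Hence so do those of $\Phi_t$.

Put $X = t + U$.  In $\Fp[[U]]$ we have $X^p = t + U^p$, so
\begin{equation}
L_p'(X)
=
\frac{1 - X^{p - 1}}{1 - X}
=
\frac{X - X^p}{X(1 - X)}
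\equiv
\frac{X - t}{X(1 - X)}
\pmod{U^p}.
\end{equation}
Comparing with~\eqref{eq:lambda-ode}, and using that $1, \ldots, p - 1$ are
invertible in $\Fp$, we find that $L_p(X) - L_p(t)$ and $\lambda_t(U)$ agree
mod $p$ in degrees less than $p$.  So do $X^p$ and $t$.  The result follows on
substituting into $\Phi$.
\end{proof}

Write $V(D, K)$ for the set of polynomials in $\Z[X, Y, Z]$ of degree less
than $D$ in $X$, and of degree less than $K$ in each of $Y$ and $Z$.  Such a
polynomial has $DK^2$ coefficients, and $\Phi_{t, m}$ is a linear form in
them.  It will be important that the size of this linear form grows only
exponentially in $m$, with no factorial.

\begin{lemma}
\label{lemma:size}
There is an absolute constant $C \geq 1$ with the following property.  Let $H
\geq 3$, let $t \in \Q \setminus \{0, 1\}$ have height at most $H$, and let $D
\geq 1$, $2 \leq K \leq H^2$ and $m \geq 0$ be integers.  Then there is a
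nonzero integer $N_{t, m}$ such that the linear form $\Phi \mapsto N_{t, m}
\Phi_{t, m}$ on $V(D, K)$ has integer coefficients of absolute value at most
$H^{C(D + K + m)}$.
\end{lemma}

\begin{proof}
We have to consider the coefficient of $U^m$ in $(t + U)^i\, t^j\,
\lambda_t(U)^k$, where $i < D$ and $j, k < K$.  Write $t = a/b$ with $|a| \leq
H$ and $1 \leq b \leq H$, and put
\begin{equation}
E = \prod_{s = 1}^K \lcm\bigl(1, \ldots, \lfloor m/s \rfloor\bigr),
\qquad
N_{t, m} = b^{D + K} \bigl(a(b - a)\bigr)^m E,
\end{equation}
an empty least common multiple being $1$.

If $n_1, \ldots, n_k$ are positive integers with sum at most $m$, then $n_1
\cdots n_k$ divides $E$.  Indeed, fix a prime $\ell$, and let $e_1 \geq \cdots
\geq e_k$ be the $\ell$-adic valuations of $n_1, \ldots, n_k$ in decreasing
order.  Then $s \ell^{e_s} \leq m$, so $\ell^{e_s}$ divides the $s$th factor
of $E$.  It now follows from~\eqref{eq:lambda-series} that $N_{t, m}$ clears
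the denominator of our coefficient.  Moreover, $\log E \ll \sum_{s \leq K} m/s
\ll m \log H$, so
\begin{equation}
\log |N_{t, m}| \ll (D + K + m) \log H.
\end{equation}

Finally, $|t|$ and $|1 - t|$ are both at least $1/H$.  So on the complex
circle $|U| = 1/(2H)$, we have $|\lambda_t(U)| \leq (2/H)\log 2 \leq 1$ and
$|t + U| \leq 2H$.  By Cauchy's inequality, our coefficient has absolute value
at most $(2H)^{D + K + m}$.
\end{proof}

\section{A zero estimate}
\label{sec:zero}

Here we show that a nonzero polynomial cannot have high order at many points.
We first eliminate $Z$, and then $Y$.

\begin{lemma}
\label{lemma:elim-Z}
Let $1 \leq K \leq D$ and $0 \neq \Phi \in V(D, K)$.  There is a nonzero
polynomial $R \in \Q[X, Y]$ with
\begin{equation}
\deg_X R < 2KD,
\qquad
\deg_Y R < 2K^2,
\end{equation}
such that whenever $\Phi$ has order at least $M \geq K$ at a point $t$, the
polynomial $R(X, t)$ is divisible by $(X - t)^{M - K}$.
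\end{lemma}

\begin{proof}
Consider the derivation
\begin{equation}
\cD = X(1 - X) \frac{\partial}{\partial X}
+ (X - Y) \frac{\partial}{\partial Z}.
\end{equation}
By~\eqref{eq:lambda-ode}, we have $(\cD\Psi)_t = (t + U)(1 - t - U)\,
\Psi_t'(U)$ for every $\Psi \in \Q[X, Y, Z]$.  So applying $\cD$ lowers the
order at $t$ by at most $1$.  It does not raise the degree in $Z$, and it
raises each of the other two degrees by at most $1$.

Put $F = \Q(X, Y)$ and $k = \deg_Z \Phi$.  We claim that $\Phi, \cD\Phi,
\ldots, \cD^k\Phi$ are linearly independent over $F$.  Let $W \subseteq F[Z]$
be the $F$-span of all the polynomials $\cD^i \Phi$.  It is closed under
$\cD$.  Suppose that it contains an element of degree $j \geq 1$, which we may
take to be monic:
\begin{equation}
\Psi = Z^j + gZ^{j - 1} + \cdots.
\end{equation}
Then $\cD\Psi$ has degree at most $j - 1$, and its coefficient of $Z^{j - 1}$
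is
\begin{equation}
X(1 - X) \biggl( \frac{\partial g}{\partial X}
+ j\, \frac{X - Y}{X(1 - X)} \biggr).
\end{equation}
This is nonzero.  For, as a rational function of $X$ over $\Q(Y)$, the second
term in the bracket has residue $-jY$ at $X = 0$, whereas a derivative has
residue zero.  Hence $W$ contains elements of every degree from $k$ down to
$0$, and $\dim W = k + 1$.  If $\cD^i\Phi$ lies in the span of $\Phi, \ldots,
\cD^{i - 1}\Phi$, then that span is closed under $\cD$, so it equals $W$ and
$i \geq k + 1$.  This proves the claim.

Now write $\cD^i\Phi = \sum_{j = 0}^k R_{ij}(X, Y) Z^j$ for $0 \leq i \leq k$,
and put $R = \det(R_{ij})$.  By the claim, $R \neq 0$.  The matrix has at most
$K$ rows, and its entries have degree less than $2D$ in $X$ and less than $2K$
in $Y$, which gives the degree bounds.  Finally, if $C_i \in \Q[X, Y]$ is the
cofactor of $R_{i0}$, then $R = \sum_{i = 0}^k C_i\, \cD^i\Phi$.  So if $\Phi$
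has order at least $M$ at $t$, then the germ $R(t + U, t)$ is divisible by
$U^{M - k}$, and hence by $U^{M - K}$.
\end{proof}

\begin{propn}
\label{propn:zero}
Let $1 \leq K \leq D$ and $0 \neq \Phi \in V(D, K)$.  Suppose that $\Phi$ has
order at least $M$ at every point of a finite set $\cT \subseteq \Q \setminus
\{0, 1\}$, where $|\cT| \geq 4K^2$ and $M \geq 6K^2$.  Then
\begin{equation}
|\cT|\, M < 16 K^3 D.
\end{equation}
\end{propn}

\begin{proof}
Take $R$ as in Lemma~\ref{lemma:elim-Z}.  Regarded as a polynomial in $Y$, it
has at most $2K^2$ coefficients, each in $\Q[X]$.  Let $f_1, \ldots, f_s$ be a
basis for their $\Q$-span, and write
\begin{equation}
R(X, Y) = \sum_{i = 1}^s f_i(X)\, g_i(Y).
\end{equation}
Since $f_1, \ldots, f_s$ are linearly independent in characteristic zero,
their Wronskian $w(X)$ is nonzero.  Its degree is less than $s \cdot 2KD \leq
4K^3D$.

There are fewer than $2K^2$ values of $t$ for which $R(X, t)$ is the zero
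polynomial.  For any other $t \in \cT$, some $g_i(t)$ is nonzero, and
replacing $f_i$ by $R(X, t)$ multiplies the Wronskian by $g_i(t)$.  So $w$
vanishes at $t$ with multiplicity at least $M - K - (s - 1) \geq M - 3K^2$.
Counting the zeros of $w$ gives
\begin{equation}
\frac{|\cT|}{2} \cdot \frac{M}{2}
\leq
\bigl(|\cT| - 2K^2\bigr)\bigl(M - 3K^2\bigr)
<
4K^3D. \qedhere
\end{equation}
\end{proof}

\section{The fibres of the truncated logarithm}
\label{sec:fibres}

Let $H \geq 3$, and let $\cA \subseteq \Q \setminus \{0, 1\}$ be a set of
numbers of height at most $H$.  If $p > 2H^2$, then $t$ and $1 - t$ are
$p$-units for every $t \in \cA$, and the elements of $\cA$ are distinct mod
$p$.  For such primes, put
\begin{equation}
m_p(\cA) = \max_{c \in \Fp} \#\{ t \in \cA : L_p(t) = c \}.
\end{equation}
The following theorem gives a power saving over the trivial bound $m_p(\cA)
\leq |\cA|$, no matter how large the primes are.

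\begin{thm}
\label{thm:fibres}
Let $H \geq 3$, and let $\cA \subseteq \Q \setminus \{0, 1\}$ be a set of $J$
numbers of height at most $H$.  Then for all $x \geq 2$,
\begin{equation}
\sum_{4H^2 < p \leq x} m_p(\cA)
\ll
\pi(x)\, J^{6/7} (\log H)^{3/7}.
\end{equation}
\end{thm}

By dyadic decomposition, it is enough to prove the same bound for the sum over
$x/2 < p \leq x$, where $x \geq 4H^2$.  We may suppose that this sum is
nonzero.  Write
\begin{equation}
\label{eq:eta}
\sum_{x/2 < p \leq x} m_p(\cA) = \eta J \frac{x}{\log x},
\qquad
h = \log H,
\qquad
\kappa = \frac{h}{\eta^2}.
\end{equation}
Then $0 < \eta \leq 2$, $h > 1$, $\kappa \geq 1/4$ and $J \leq 2H^2 \leq x$.
The bound that we want is $\eta^7 J \ll h^3$, or equivalently $\eta J \ll
\kappa^3$.

Take $C$ as in Lemma~\ref{lemma:size}, and put $\gamma = 200C$ and $K = \lceil
\gamma^2 \kappa \rceil$.  Since $K \leq 2\gamma^2\kappa$, it suffices to show
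that $\eta J < 10^4 \gamma \kappa K^2$.  \emph{From here to the end of the
proof}, we assume for a contradiction that
\begin{equation}
\label{eq:assume}
\eta J \geq 10^4\, \gamma \kappa K^2.
\end{equation}

For each prime $p \in (x/2, x]$, choose $c_p \in \Fp$ attaining the maximum in
the definition of $m_p(\cA)$.  Call $t \in \cA$ and $p$ \textbf{adjacent} if
$L_p(t) = c_p$.  We begin by discarding the points and primes that have few
neighbours.

\begin{lemma}
\label{lemma:prune}
There are nonempty sets $\cT \subseteq \cA$ and $\cP$ of primes in $(x/2, x]$
such that:
\begin{enumerate}
\item[(i)]
each $p \in \cP$ is adjacent to at least $\eta J/4$ elements of $\cT$;
\item[(ii)]
for each $t \in \cT$, the product of the primes in $\cP$ adjacent to $t$ is at
least $e^{\eta x/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:eta}, there are $\eta J x/\log x$ adjacent pairs.  Repeatedly
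delete any prime with fewer than $\eta J/4$ remaining neighbours, and any
point with fewer than $\eta x/(4 \log x)$ remaining neighbours.  There are at
most $2x/\log x$ primes and $J$ points, so this destroys at most three
quarters of the pairs.  Let $\cP$ and $\cT$ be the primes and points that
survive.  Then (i) holds, and so does (ii), because $\log p \geq
\frac{1}{2}\log x$ for $p \in \cP$.
\end{proof}

We need three more parameters:
\begin{equation}
T = \biggl\lceil \frac{12Kx}{\eta J} \biggr\rceil,
\qquad
D = \biggl\lceil \frac{2JT}{K^2} \biggr\rceil,
\qquad
M = \biggl\lceil \frac{x}{\gamma\eta\kappa} \biggr\rceil.
\end{equation}
The plan is to construct a polynomial in $V(D, K)$ with order at least $T$ at
the points of $\cT$, and then to prove that it actually has order at least $M$
there.

\begin{lemma}
\label{lemma:params}
The following inequalities hold:
\begin{gather}
6K^2 \leq M \leq \frac{2\eta x}{\gamma h} \leq \frac{x}{2},
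\qquad
T \leq M,
\\
K \leq D \leq \frac{96x}{\eta K} \leq M,
\qquad
4K^2 \leq \frac{\eta J}{4} \leq |\cT|,
\qquad
2 \leq K \leq H^2.
\end{gather}
\end{lemma}

\begin{proof}
Since $x \geq J$ and $\eta \leq 2$, our assumption~\eqref{eq:assume} gives
\begin{equation}
\label{eq:large}
\frac{x}{\eta} \geq \frac{\eta J}{4} \geq 2500\, \gamma\kappa K^2,
\end{equation}
where $\gamma\kappa \geq 50$.  So $M \geq 2500K^2$, and $M \leq
2x/(\gamma\eta\kappa) = 2\eta x/(\gamma h) \leq x/2$.  Next, $12Kx/(\eta J)
\geq 1$, so by~\eqref{eq:assume},
\begin{equation}
T \leq \frac{24Kx}{\eta J}
\leq \frac{24x}{10^4 \gamma\kappa K}
\leq M.
\end{equation}
By~\eqref{eq:large}, we have $2JT/K^2 \geq 24x/(\eta K) \geq K$.  Hence $D
\geq K$, and
\begin{equation}
D \leq \frac{4JT}{K^2}
\leq \frac{96x}{\eta K}
\leq \frac{96x}{\gamma^2\eta\kappa}
\leq M.
\end{equation}
The bounds on $\eta J/4$ follow from~\eqref{eq:large} and
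Lemma~\ref{lemma:prune}(i).  They imply that $4K^2 \leq J \leq 2H^2$, so $K
\leq H^2$.  Finally, $K \geq \gamma^2/4 \geq 2$.
\end{proof}

Siegel's lemma (Lemma~2.9.1 of~\cite{BG}) implies the following.  Given at
most $n/2$ homogeneous linear equations in $n$ unknowns, with integer
coefficients of absolute value at most $A \geq 1$, there is a nonzero integer
solution whose entries have absolute value at most $nA$.

\begin{lemma}
\label{lemma:construct}
There is a nonzero $\Phi \in V(D, K)$ that has order at least $T$ at every
point of $\cT$, and is such that for all $t \in \cT$ and $m < M$, the integer
$N_{t, m}\Phi_{t, m}$ has absolute value at most $e^{\eta x/10}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lemma:size} and~\ref{lemma:params}, for $t \in \cT$ and $m <
M$, the linear form $N_{t, m}\Phi_{t, m}$ has integer coefficients of absolute
value at most $A = H^{3CM}$.  We require the forms with $m < T$ to vanish.
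These are at most $JT$ equations in $n = DK^2 \geq 2JT$ unknowns, so there is
a nonzero solution $\Phi$ with coefficients of absolute value at most $nA$.

Since $n \leq M^2 \leq H^{2M}$, for all $t \in \cT$ and $m < M$ we have
\begin{equation}
|N_{t, m}\Phi_{t, m}|
\leq n^2A^2
\leq H^{10CM}
\leq \exp\biggl(\frac{20C\eta x}{\gamma}\biggr)
= e^{\eta x/10}. \qedhere
\end{equation}
\end{proof}

So far, the construction has taken place in characteristic zero.  The next
lemma is where the primes do their work.

\begin{lemma}
\label{lemma:extrapolate}
The polynomial $\Phi$ of Lemma~\ref{lemma:construct} has order at least $M$ at
every point of $\cT$.
\end{lemma}

\begin{proof}
Let $p \in \cP$, and consider
\begin{equation}
\phi_p(X) = \Phi\bigl(X,\, X^p,\, L_p(X) - c_p\bigr) \in \Fp[X].
\end{equation}
Its degree is less than $D + 2Kp \leq 3Kx$.  If $t \in \cT$ is adjacent to
$p$, then $c_p = L_p(t)$.  Since $T \leq M \leq x/2 < p$,
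Lemma~\ref{lemma:reduce} shows that $\phi_p$ vanishes at $t$ with multiplicity
at least $T$.  There are at least $\eta J/4$ such points $t$, and they are
distinct mod $p$.  So $\phi_p$ has at least $\eta JT/4 \geq 3Kx$ zeros,
counted with multiplicity.  Hence $\phi_p = 0$.

Now let $t \in \cT$ and $m < M$.  For each $p \in \cP$ adjacent to $t$, we
have $m < p$ and $\phi_p = 0$, so Lemma~\ref{lemma:reduce} gives $\Phi_{t, m}
\equiv 0 \pmod{p}$.  The integer $N_{t, m}\Phi_{t, m}$ is therefore divisible
by the product of all these primes, which is at least $e^{\eta x/8}$ by
Lemma~\ref{lemma:prune}(ii).  But its absolute value is at most $e^{\eta
x/10}$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
By Lemmas~\ref{lemma:params} and~\ref{lemma:extrapolate}, we can apply
Proposition~\ref{propn:zero} to $\Phi$.  It gives
\begin{equation}
\frac{\eta J}{4} \cdot \frac{x}{\gamma\eta\kappa}
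\leq |\cT|\, M
< 16K^3D
\leq \frac{1536\, K^2 x}{\eta}.
\end{equation}
Hence $\eta J < 6144\, \gamma\kappa K^2$, contradicting~\eqref{eq:assume}.
\end{proof}

\begin{remark}
The saving comes from having two variables, $Y$ and $Z$, that each become a
polynomial of degree about $p$ on reduction.  Giving both of them degree $K$
multiplies the number of unknowns by $K^2$, but multiplies the degree of
$\phi_p$ only by about $K$.  This lets us take $D$ as small as $O(x/(\eta
K))$, so that the coefficients of $\Phi$ are small compared with the product
of the primes.
\end{remark}

\section{The least non-Wieferich base}
\label{sec:least}

We can now prove the main result.  All that is needed is an integer that can
be written in many ways as a difference of two products of small primes.

\begin{thm}
\label{thm:tail}
For all $x, y \geq 2$,
\begin{equation}
\#\{ p \leq x : \ell_p > y \}
\ll
\pi(x) \exp\biggl( -\frac{\sqrt{y}}{40 \log y} \biggr).
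\end{equation}
\end{thm}

\begin{proof}
The statement is trivial for bounded $y$, so we may assume that $y$ is large.
We may also assume that $y < 4(\log x)^2$, since otherwise the left-hand side
is zero by Lenstra's bound~\cite{Len}.  Put
\begin{equation}
r = \biggl\lfloor \frac{\sqrt{y}}{20 \log y} \biggr\rfloor \geq 1,
\qquad
H = y^r,
\end{equation}
so that $H \leq e^{\sqrt{y}/20} \leq x^{1/10}$.

Let $\cN$ be the set of products of $r$ distinct primes not exceeding $y$.
Its elements are at most $H$, and
\begin{equation}
|\cN|
= \binom{\pi(y)}{r}
\geq \biggl( \frac{y}{r \log y} \biggr)^r
\geq \bigl(20\sqrt{y}\,\bigr)^r.
\end{equation}
So there are at least $|\cN|^2/4 \geq 100^r H$ pairs $a > b$ in $\cN$.  Their
differences lie between $1$ and $H$, so some difference $k$ occurs at least
$100^r$ times.  Put
\begin{equation}
\cA = \{ a/k : a \in \cN,\ a - k \in \cN \}.
\end{equation}
This is a set of $J \geq 100^r$ numbers of height at most $H$, none of which
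is $0$ or $1$.

Suppose that $p > 4H^2$ and $\ell_p > y$.  Then $q_p$ vanishes on $\cN$.  By
Corollary~\ref{cor:difference}, $L_p$ takes the constant value $q_p(k)$ on
$\cA$, so $m_p(\cA) = J$.  Theorem~\ref{thm:fibres} therefore gives
\begin{equation}
\#\{ p \leq x : \ell_p > y \}
\ll
H^2 + \pi(x)\, 100^{-r/7} (\log H)^{3/7}.
\end{equation}
The first term is at most $x^{3/10} e^{-\sqrt{y}/20}$, which is within the
stated bound.  So is the second, because $\log H \leq \sqrt{y}$ and $(\log
100)/140 > 1/40$.
\end{proof}

\begin{cor}
For every $\theta \in (0, 1/2)$ and $k \geq 1$,
\begin{equation}
\sum_{p \leq x} \exp\bigl(\ell_p^{\,\theta}\bigr) \ll_\theta \pi(x),
\qquad
\sum_{p \leq x} \ell_p^{\,k} \ll_k \pi(x).
\end{equation}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:tail}, the first sum is
\begin{equation}
\ll
\pi(x) + \pi(x) \sum_{y = 2}^\infty
\exp\biggl( (y + 1)^\theta - \frac{\sqrt{y}}{40 \log y} \biggr),
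\end{equation}
and the series converges.  The second bound follows from the first.
\end{proof}

\begin{cor}
Let $\psi$ be any function tending to infinity.  Then the primes $p$ with
$\ell_p \leq \psi(p)$ have density one.
\end{cor}

\begin{proof}
For fixed $y$, all but finitely many of the primes with $\ell_p > \psi(p)$
satisfy $\ell_p > y$.  So their upper density is $O(\exp(-\sqrt{y}/(40 \log
y)))$.  Now let $y \to \infty$.
\end{proof}

Taking $\psi(p) = \log\log p$, for instance, shows that Granville's
conjectured bound holds on a set of primes of density one.

\section{Averaging over the base}
\label{sec:bases}

Theorem~\ref{thm:tail} says that few primes are Wieferich to \emph{all} small
bases.  In fact, a typical prime is Wieferich to only a small proportion of
them, and the same is true with $0$ replaced by any other value of the Fermat
quotient.  For an integer $B \geq 3$, put
\begin{equation}
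\mu_p(B) = \max_{u \in \Fp} \#\{ 1 \leq a \leq B : p \nmid a,\ q_p(a) = u \}.
\end{equation}

\begin{thm}
\label{thm:bases}
For all $B \geq 3$ and $x \geq B^3$,
\begin{equation}
\sum_{p \leq x} \mu_p(B) \ll \pi(x)\, B^{13/14} (\log B)^{3/14}.
\end{equation}
\end{thm}

\begin{proof}
The primes $p \leq 4B^2$ contribute at most $4B^3$, which is within the stated
bound because $\pi(x) \gg B^3/\log B$.  For $1 \leq k < B$, put $\cA_k = \{
a/k : k < a \leq B \}$.

Let $p > 4B^2$, and choose $u$ attaining the maximum in the definition of
$\mu_p(B)$.  There are $\binom{\mu_p(B)}{2}$ pairs $1 \leq b < a \leq B$ with
$q_p(a) = q_p(b) = u$.  By Corollary~\ref{cor:difference}, those with $a - b =
k$ give distinct points of $\cA_k$ at which $L_p$ takes the value $q_p(k) -
u$.  Hence
\begin{equation}
\binom{\mu_p(B)}{2} \leq \sum_{k = 1}^{B - 1} m_p(\cA_k).
\end{equation}
Applying Theorem~\ref{thm:fibres} to each $\cA_k$, with $H = B$, gives
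\begin{equation}
\sum_{4B^2 < p \leq x} \mu_p(B)^2
\ll
\pi(x)\, B^{13/7} (\log B)^{3/7}.
\end{equation}
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

Since $B$ can be held fixed while $x$ tends to infinity, we obtain a statement
about individual bases.

\begin{cor}
For all but $O(B^{0.97})$ of the integers $1 \leq a \leq B$, the Wieferich
primes to base $a$ have lower density at most $B^{-1/25}$.  Equivalently, the
primes that are not Wieferich to base $a$ have upper density at least $1 -
B^{-1/25}$.
\end{cor}

\begin{proof}
Let $W_a(x)$ be the number of Wieferich primes $p \leq x$ to base $a$, and put
$\delta_a = \liminf_{x \to \infty} W_a(x)/\pi(x)$.  We have $\sum_{a \leq B}
W_a(x) \leq \sum_{p \leq x} \mu_p(B)$.  So by Theorem~\ref{thm:bases},
\begin{equation}
\sum_{a \leq B} \delta_a \ll B^{13/14} (\log B)^{3/14}.
\end{equation}
The result follows, since $13/14 + 1/25 < 0.97$.
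\end{proof}

\begin{remark}
The argument does not identify the exceptional bases, and it cannot be applied
to a single base $a$.  Theorem~\ref{thm:fibres} is nontrivial only when the
number of points is large compared with $(\log H)^3$.  But for fixed $k$, the
equation $a^i - a^j = k$ has at most one solution with $i > j \geq 0$, so the
powers of one base supply too few points.
\end{remark}

\end{document}
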